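\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\hpi}{\frac{\pi}{2}}
\newcommand{\p}{\partial}
\newcommand{\dd}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\hT}{\widehat{\Theta}}
\newcommand{\hc}{\widehat{\chi}}
\newcommand{\hp}{\widehat{\phi}}
\newcommand{\vs}{\varsigma}
\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
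\theoremstyle{remark}
\newtheorem{rk}[prop]{Remark}

\title[The tangent Lagrangian phase flow in arbitrary phase]{The tangent Lagrangian phase flow in arbitrary phase and the necessity of tan-concavity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C55; Secondary 53E30, 35D40}
\keywords{deformed Hermitian Yang-Mills metric, viscosity solution, finite time singularity}

\begin{document}
\begin{abstract}
We study the tangent Lagrangian phase flow (TLPF) for deformed Hermitian Yang-Mills (dHYM) metrics with no restriction on the phase $\hT$. From any almost calibrated potential the flow exists for all time as a unique viscosity solution. Whenever a dHYM metric exists, the flow is smooth after a finite time and converges exponentially to such a metric. The same holds for the line bundle mean curvature flow from any potential. Weak solutions cannot be avoided: on every compact K\"ahler manifold of dimension $n\geq2$ which carries almost calibrated potentials, the TLPF stays smooth for all of them if and only if $|\hT|\geq(n-1)\hpi$, and the line bundle mean curvature flow becomes singular for some of them in every phase. The latter answers a question of Takahashi. Finally, a $C$-subsolution guarantees convergence exactly in the range $\hT\geq(n-2)\hpi$.
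\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $(X,\alpha)$ be a compact connected K\"ahler manifold of complex dimension $n$, and fix a closed real $(1,1)$-form $\hc$. To a potential $\phi\in C^\infty(X;\R)$ we attach the form $\chi_\phi:=\hc+\dd\phi$, its eigenvalues $\lambda[\phi]\in\R^n$ with respect to $\alpha$, and its Lagrangian phase
\[
\Theta[\phi]:=\theta(\lambda[\phi]),\qquad \theta(\lambda):=\sum_{i=1}^n\arctan\lambda_i .
\]
We fix $\hT\in(-n\hpi,n\hpi)$ and assume that $Z:=\int_X(\alpha+\sqrt{-1}\chi_\phi)^n$ satisfies $Ze^{-\sqrt{-1}\hT}>0$. A \emph{deformed Hermitian Yang-Mills (dHYM) metric} is a smooth solution of
\begin{equation}\label{dHYM}
\Theta[\phi]=\hT .
\end{equation}
This equation is mirror to the special Lagrangian equation \cite{LYZ01}, and its analytic theory was begun by Jacob-Yau \cite{JY17}. Phases greater than $(n-2)\hpi$ are called \emph{supercritical}, and those greater than $(n-1)\hpi$ \emph{hypercritical}. A \emph{$C$-subsolution} in the sense of Collins-Jacob-Yau \cite{CJY20} is a potential whose eigenvalues satisfy $\sum_{i\neq j}\arctan\lambda_i>\hT-\hpi$ everywhere, for every $j$.

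The parabolic approaches to \eqref{dHYM} which concern us have the form
\begin{equation}\label{flow}
\dot\phi=F[\phi]:=\vs(\Theta[\phi]),
\end{equation}
where $I\ni\hT$ is an open interval and $\vs\colon I\to\R$ is a smooth diffeomorphism with $\vs'>0$ and $\vs(\hT)=0$. For an open interval $J$, let $\cH_J$ be the set of potentials whose phase takes values in $J$. For $\phi_0\in\cH_I$, let $T(\phi_0)\in(0,\infty]$ be the maximal existence time of the smooth solution of \eqref{flow} with initial value $\phi_0$. Three choices of $\vs$ have been studied.
\begin{itemize}
\item The \emph{line bundle mean curvature flow} (LBMCF) of \cite{JY17} has $\vs(\sigma)=\sigma-\hT$ and $I=\R$.
\item The \emph{tangent Lagrangian phase flow} (TLPF) of Takahashi \cite{Tak20} has $\vs(\sigma)=\tan(\sigma-\hT)$ and $I=(\hT-\hpi,\hT+\hpi)$. Here $\cH_I$ is the space $\cH$ of \emph{almost calibrated} potentials, and the TLPF is the gradient flow of the Kempf-Ness functional of Collins-Yau \cite{CY21}.
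\item The \emph{cotangent flow} of Fu-Yau-Zhang \cite{FYZ24} has $\vs(\sigma)=\cot(n\hpi-\sigma)-\cot(n\hpi-\hT)$ and $I=((n-2)\hpi,n\hpi)$. It is the TLPF when $\hT=(n-1)\hpi$.
\end{itemize}

Takahashi discovered that $\tan(\theta-\hT)$ is concave when $\hT$ is hypercritical, and deduced the following theorem. The endpoint case is contained in \cite[Theorem 1.2]{FYZ24}.
\begin{thm}[\cite{Tak20,FYZ24}]\label{known1}
If $\hT\geq(n-1)\hpi$, then the TLPF satisfies $T(\phi_0)=\infty$ for every $\phi_0\in\cH$. If $\hT>(n-1)\hpi$ and a $C$-subsolution exists, then it converges smoothly to a dHYM metric.
\end{thm}
The other two flows are also understood where they are concave. The cotangent flow exists for all time, and converges if there is a supercritical $C$-subsolution \cite{FYZ24}. The LBMCF exists for all time from hypercritical data \cite{Tak21}, and converges from a hypercritical $C$-subsolution \cite{CJY20}. Takahashi asked in \cite[Section 1]{Tak20} whether hypercritical initial data can be replaced here by almost calibrated data. Without concavity much less is known. Han-Jin \cite{HJ20} proved convergence of the LBMCF from data which are $C^2$-close to a dHYM metric. Chan-Jacob \cite{CJ23} found a finite time singularity of the LBMCF with Calabi symmetry on the blow-up of projective space, and showed that supercritical data with this symmetry give long time solutions.

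The elliptic theory has advanced further. The next theorem is due to Lin in the supercritical case, following Collins-Jacob-Yau, and to Fu-Yau-Zhang in the critical case.
\begin{thm}[\cite{CJY20,Lin23,FYZ25}]\label{known2}
If $n\geq2$, $\hT\geq(n-2)\hpi$ and a $C$-subsolution exists, then there is a dHYM metric.
\end{thm}

It is therefore natural to ask whether Theorem \ref{known1} holds in all phases. Our first main theorem says that, for smooth solutions, concavity is a necessary condition for long time existence. We call a smooth function concave (convex) on an open set if its Hessian is negative (positive) semidefinite there.
\begin{thm}\label{sing}
Let $n\geq2$, and let $J\Subset I$ be an open interval such that $\vs\circ\theta$ is neither concave nor convex on $\theta^{-1}(J)$. Then for every $\tau>0$ the set
\[
\{\phi_0\in\cH_J\mid T(\phi_0)<\tau\}
\]
contains a $C^0$-open and $C^1$-dense subset of $\cH_J$.
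\end{thm}
\begin{cor}\label{singcor}
Let $n\geq2$ and $\cH\neq\emptyset$.
\begin{enumerate}
\item The TLPF satisfies $T(\phi_0)=\infty$ for all $\phi_0\in\cH$ if and only if $|\hT|\geq(n-1)\hpi$.
\item Suppose that $|\hT|<(n-1)\hpi$ and that $\hp$ is a dHYM metric. For both the TLPF and the LBMCF, and for every $\e>0$, there is $\phi_0\in\cH$ with
\[
\|\phi_0-\hp\|_{C^1}<\e,\qquad |\Theta[\phi_0]-\hT|<\e,\qquad T(\phi_0)<\e .
\]
\item For every $\hT$, the LBMCF satisfies $T(\phi_0)<\infty$ for some $\phi_0\in\cH$.
\end{enumerate}
\end{cor}

Our second main theorem says that the flow passes through these singularities, and that both conclusions of Theorem \ref{known1} then hold in every phase. Viscosity solutions are defined in Section \ref{visc}.
\begin{thm}\label{conv}
Let $n$, $\hT$ and $\vs$ be arbitrary, and let $\phi_0\in\cH_I$.
\begin{enumerate}
\item There is a unique viscosity solution $\phi\in C^0(X\times[0,\infty))$ of \eqref{flow} with initial value $\phi_0$. It agrees with the smooth solution for $t<T(\phi_0)$, and for each $t>0$ the function $\phi_t:=\phi(\cdot,t)$ satisfies
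\[
\min_X\Theta[\phi_0]\leq\Theta[\phi_t]\leq\max_X\Theta[\phi_0]
\]
in the viscosity sense.
\item If a dHYM metric $\hp$ exists, then $\phi$ is smooth on $X\times[T_*,\infty)$ for some $T_*<\infty$, and $\phi_t$ converges to $\hp$ plus a constant, exponentially fast in every $C^k$-norm. One can take
\[
T_*=C\big(1+\osc_X(\phi_0-\hp)\big),
\]
where $C$ depends on $\phi_0$ only through an upper bound for $\max_X|F[\phi_0]|$.
\end{enumerate}
\end{thm}
Conversely, if the flow is eventually smooth and converges in $C^\infty$, its limit is clearly a dHYM metric. So the hypothesis in (2) is necessary as well as sufficient. We can also say exactly when it may be replaced by the hypothesis of Theorem \ref{known1}.
\begin{cor}\label{subcor}
Let $n\geq2$.
\begin{enumerate}
\item If $\hT\geq(n-2)\hpi$ and a $C$-subsolution exists, then the conclusion of Theorem \ref{conv} (2) holds for every $\phi_0\in\cH_I$.
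\item For each $\hT\in(-n\hpi,(n-2)\hpi)$ there is a triple $(X,\alpha,\hc)$ of dimension $n$ and phase $\hT$ which has an almost calibrated $C$-subsolution but no dHYM metric.
\end{enumerate}
\end{cor}

Some comments on these results are in order.
\begin{itemize}
\item The answer to Takahashi's question is negative for smooth solutions, by Corollary \ref{singcor} (3), and positive for viscosity solutions, by Corollary \ref{subcor} (1). Corollary \ref{singcor} (2) shows that the long time existence results of \cite{CJ23} and \cite{HJ20} fail if symmetry is dropped in the first, or if $C^2$ is replaced by $C^1$ in the second.
\item To our knowledge, Theorem \ref{conv} is the first convergence theorem for any of these flows, on a general manifold and with general initial data, which allows non-supercritical phases. It shows in particular that a smooth long time solution has no singularity at infinity when a dHYM metric exists.
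\item Theorem \ref{sing} parallels the theorem of Neves \cite{Nev13} for the Lagrangian mean curvature flow. For that flow, singularities with small phase oscillation were recently constructed in \cite{SS26,Sze26}. Our proof is different and uses no singularity model. It compares phases at a mountain pass point, in the spirit of the Morse-theoretic uniqueness argument of Thomas-Yau \cite{TY02}.
\item The existence part of Theorem \ref{conv} uses the standard theory \cite{CIL92}, which Chen-Pang \cite{CP09} applied to Lagrangian graphs over $\R^n$. The main point is the decay of the oscillation, which has to be proved with neither concavity nor uniform ellipticity. We use the sliding paraboloids of Savin \cite{Sav07}, and then the small perturbation theorem of Y.~Wang \cite{Wan13}.
\item Unlike Theorem \ref{known1}, Corollary \ref{subcor} (1) relies on the elliptic theory and does not reprove it. We do not describe the singular set of the flow, nor its limit when no dHYM metric exists. For the cotangent flow in the boundary case, see \cite{Mur26}.
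\end{itemize}

Section \ref{fnd} contains the linear algebra and the comparison principle used throughout. Theorem \ref{sing} and Corollary \ref{singcor} are proved in Section \ref{nec}. We construct the viscosity flow in Section \ref{lte}. In Section \ref{cvg} we prove that it converges, and we deduce Corollary \ref{subcor}.

\section{Foundations}\label{fnd}
\subsection{Notations and formulas}
For a Hermitian form $A$ on an $n$-dimensional Hermitian space $(V,\alpha)$, we write $\Theta(A)$ for the sum of the arctangents of its eigenvalues, and $\|A\|$ for its operator norm. The function $\Theta$ is smooth. Its derivative at $A$ is $B\mapsto\Tr((\Id+A^2)^{-1}B)$, which is positive on non-zero $B\geq0$.
\begin{lem}\label{alg}
Let $A$ and $B$ be Hermitian forms on $(V,\alpha)$.
\begin{enumerate}
\item If $A\leq B$, then $\Theta(A)\leq\Theta(B)$. In general $|\Theta(A)-\Theta(B)|\leq n\|A-B\|$.
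\item If $e^{-s}\alpha\leq\alpha'\leq e^s\alpha$, then the phases of $A$ with respect to $\alpha$ and $\alpha'$ differ by at most $ns/2$.
\item For every complex hyperplane $W\subset V$ we have $|\Theta(A)-\Theta(A|_W)|<\hpi$. In particular, if $A|_W\leq B|_W$, then $\Theta(A)<\Theta(B)+\pi$.
\end{enumerate}
\end{lem}
\begin{proof}
All three follow from the min-max description of the eigenvalues $\lambda_1\geq\dots\geq\lambda_n$ of $A$, and (1) is immediate. In (2), the $j$-th eigenvalue with respect to $\alpha'$ lies between $e^{-s}\lambda_j$ and $e^s\lambda_j$, and $|\frac{d}{ds}\arctan(e^s\lambda)|\leq\frac12$. In (3), the eigenvalues of $A|_W$ interlace those of $A$, so $\arctan\lambda_n\leq\Theta(A)-\Theta(A|_W)\leq\arctan\lambda_1$.
\end{proof}
In a holomorphic coordinate ball, let $\Theta_x(B)$ be the phase of $\hc(x)+B$ with respect to $\alpha(x)$. After shrinking the ball slightly, (1) and (2) give
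\begin{equation}\label{unif}
|\Theta_x(B)-\Theta_y(B')|\leq C\big(|x-y|+\|B-B'\|\big).
\end{equation}
It is important that $C$ does not depend on $B$ and $B'$.

Along a smooth solution of \eqref{flow}, the function $\dot\phi$ solves the linearized equation. So the maximum principle gives
\begin{equation}\label{mp}
\min_XF[\phi_0]\leq\dot\phi\leq\max_XF[\phi_0].
\end{equation}
We also note that \eqref{flow} is preserved by the symmetry
\begin{equation}\label{sym}
(\hc,\ \phi,\ \hT,\ \vs(\sigma))\longmapsto(-\hc,\ -\phi,\ -\hT,\ -\vs(-\sigma)).
\end{equation}

\subsection{Viscosity solutions}\label{visc}
Put $g:=\vs^{-1}\colon\R\to I$, so that $g(0)=\hT$. Then \eqref{flow} reads
\begin{equation}\label{gflow}
g(\dot\phi)=\Theta[\phi],
\end{equation}
and both sides make sense for every smooth function. For the TLPF, $g(a)=\hT+\arctan a$.
\begin{dfn}
An upper semicontinuous function $u$ on $X\times(0,T)$ is a \emph{subsolution} if $g(\dot q)\leq\Theta[q]$ at every local maximum point of $u-q$, for every smooth local function $q$. A lower semicontinuous function $v$ is a \emph{supersolution} if $g(\dot q)\geq\Theta[q]$ at every local minimum point of $v-q$. A \emph{viscosity solution} is a continuous function with both properties.
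\end{dfn}
\begin{lem}[Comparison principle]\label{comp}
Let $u$ and $-v$ be bounded and upper semicontinuous on $X\times[0,T)$. Suppose that $u$ is a subsolution, $v$ is a supersolution, and $u\leq v$ at $t=0$. If $\inf g'>0$, or if one of $u,v$ is uniformly Lipschitz in $t$, then $u\leq v$.
\end{lem}
\begin{proof}
Otherwise, for some $\eta>0$, the function $u-v-\eta/(T-t)$ has a positive maximum at a point $(x_0,t_0)$ with $0<t_0<T$. In holomorphic coordinates centered at $x_0$ put
\[
\widetilde u:=u-\frac{\eta}{T-t}-|x|^4-(t-t_0)^4 .
\]
Then $\widetilde u-v$ has a strict maximum at $(0,t_0)$. On a fixed compact neighborhood, maximize
\[
\widetilde u(x,t)-v(y,s)-\frac k2\big(|x-y|^2+(t-s)^2\big).
\]
The maximum points $(x_k,t_k,y_k,s_k)$ tend to $(0,t_0,0,t_0)$ as $k\to\infty$. Put $b_k:=k(t_k-s_k)$. We apply the theorem on sums \cite[Theorem 3.2]{CIL92} in the space-time variables, and take the $(1,1)$-parts of the spatial blocks of the resulting matrices. This gives Hermitian matrices $P_k\leq Q_k$ with
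\[
g\Big(b_k+\frac{\eta}{(T-t_0)^2}+o(1)\Big)\leq\Theta_{x_k}(P_k+o(1)),\qquad g(b_k)\geq\Theta_{y_k}(Q_k).
\]
By Lemma \ref{alg} (1) and \eqref{unif}, we get $g(b_k+\eta/T^2)-g(b_k)\leq o(1)$. This is impossible if $\inf g'>0$. It is also impossible if $b_k$ is bounded, which is the case when $u$ or $v$ is Lipschitz in $t$, by maximality in the corresponding time variable.
\end{proof}

\section{Necessity of concavity}\label{nec}
The idea is to start the flow near the maximum of two smooth potentials. If concavity fails, the flow must rise so quickly along the corner that two components of a certain superlevel set merge. At the point where they merge, the Hessian is controlled on a hyperplane, and Lemma \ref{alg} (3) shows that a smooth solution cannot rise so quickly.

\subsection{A mountain pass lemma}
\begin{lem}\label{pass}
Let $h\in C^\infty(X\times[0,\tau])$ and $p_\pm\in X$ satisfy $h(p_\pm,t)>0$ for all $t$. Put
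\[
c(t):=\sup_\gamma\min_\gamma h(\cdot,t),
\]
where $\gamma$ runs over the paths from $p_-$ to $p_+$. If $c(0)<0<c(\tau)$, then there is a point $(x,t)$ such that $\dot h(x,t)\geq0$ and $x$ is a critical point of $h(\cdot,t)$ at which the real Hessian has at most one positive eigenvalue.
\end{lem}
\begin{proof}
The hypotheses are open and the conclusion is closed under $C^2$-limits, so we may perturb $h$. Embed $X$ smoothly in a Euclidean space. For each $t$, Sard's theorem shows that $h(\cdot,t)+l$ is a Morse function for almost every linear function $l$. By Fubini's theorem we may thus assume that $h(\cdot,t)$ is Morse for almost every $t$.

The function $c$ is Lipschitz, and $\min\{c,0\}$ is larger at $\tau$ than at $0$. Hence there is $t_0\in(0,\tau)$ such that $h(\cdot,t_0)$ is Morse, $c(t_0)<0$, and $c'(t_0)$ exists and is positive. For $t$ near $t_0$, the function $h(\cdot,t)$ is Morse, and its critical points form finitely many smooth curves $x_j(t)$, along each of which the signature is constant.

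Fix such a $t$. For $s$ near $c(t)$ the set $\{h(\cdot,t)\geq s\}$ contains $p_\pm$. These points lie in the same path component if $s<c(t)$, and in different ones if $s>c(t)$. As $s$ decreases through $c(t)$, the homotopy type of the set changes by attaching a $k$-cell for each critical point at this level with exactly $k$ positive eigenvalues \cite[\S3]{Mil63}. Only a $1$-cell can join two components. So $c(t)=h(x_j(t),t)$ for some $j$ with exactly one positive eigenvalue.

The same $j$ occurs along a sequence $t_i\downarrow t_0$. Since $x_j(t_0)$ is critical, we conclude that $\dot h(x_j(t_0),t_0)=c'(t_0)>0$.
\end{proof}

\subsection{A criterion for singularities}
\begin{prop}\label{crit}
Let $J\Subset I$, and let $\psi,\rho\in C^\infty(X;\R)$ satisfy $\psi\pm\rho\in\cH_J$. Put $\bar F:=\frac12(F[\psi+\rho]+F[\psi-\rho])$. Suppose that for some $p\in X$ and $N>0$,
\begin{equation}\label{gain}
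\rho(p)=0,\qquad d\rho(p)\neq0,\qquad \Theta[\psi-N\rho^2](p)+\pi<g(\bar F(p)).
\end{equation}
Then there are $C,\e_0>0$ such that for $0<\e<\e_0$, every $\phi_0\in\cH_J$ with $\|\phi_0-\psi-|\rho|\|_{C^0}\leq\e$ satisfies $T(\phi_0)\leq C\e$.
\end{prop}
\begin{proof}
Put $K:=\sup_J|\vs|$. By \eqref{gain} there are $\eta>0$ and an open neighborhood $U$ of $p$ such that, with $b_0:=\bar F(p)-3\eta$,
\begin{equation}\label{onU}
\Theta[\psi-N\rho^2]+\pi<g(b_0)-\eta,\qquad \bar F>b_0+2\eta\qquad\text{on }U.
\end{equation}
Choose $b\in C^\infty(X;\R)$ such that $b\geq b_0$ on $X$, $b>K$ on $X\setminus U$, and $b=b_0$ on a connected open neighborhood $U'\subset U$ of $p$. Choose $p_\pm\in U'$ with $\pm\rho(p_\pm)>0$. None of these choices depends on $\e$ or $\phi_0$.

Put $\tau:=4\e/\eta$ and suppose that $T(\phi_0)>\tau$. The smooth solution $\phi$ satisfies $|\dot\phi|\leq K$ by \eqref{mp}. The two functions
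\[
\psi\pm\rho-\e+t\big(F[\psi\pm\rho]-\eta\big)
\]
satisfy the subsolution inequality strictly at $t=0$, so they are subsolutions on $[0,\tau]$ if $\e_0$ is small. Initially they lie below $\phi_0$. By Lemma \ref{comp} they stay below $\phi$, and so does their average:
\begin{equation}\label{low}
\phi\geq\psi-\e+t(\bar F-\eta)\qquad\text{on }X\times[0,\tau].
\end{equation}
We check the hypotheses of Lemma \ref{pass} for
\[
h:=\phi-\big(\psi-N\rho^2+2\e+tb\big).
\]
First, $h(p_\pm,t)\geq|\rho(p_\pm)|-3\e-(K+|b_0|)\tau>0$ if $\e_0$ is small. Second, every path from $p_-$ to $p_+$ meets $\{\rho=0\}$, where $h(\cdot,0)\leq-\e$. So $c(0)<0$. Third, \eqref{onU} and \eqref{low} give $h(\cdot,\tau)\geq-3\e+\tau\eta=\e$ on $U'$. So $c(\tau)>0$.

Let $(x,t)$ be the point given by Lemma \ref{pass}. There we have $K\geq\dot\phi\geq b(x)\geq b_0$, and in particular $x\in U$. The real Hessian of $h(\cdot,t)$ at $x$ is non-positive on a real hyperplane, so $\dd h\leq0$ on the complex hyperplane contained in it. By Lemma \ref{alg} (3), Lemma \ref{alg} (1) and \eqref{onU}, at this point
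\[
g(b_0)\leq g(\dot\phi)=\Theta[\phi_t]<\Theta[\psi-N\rho^2+tb]+\pi\leq g(b_0)-\eta+C_1\tau ,
\]
where $C_1$ depends only on $b$ and $\alpha$. This is a contradiction if $\e_0$ is small.
\end{proof}

\subsection{Construction of the initial data}
Fix any point $p\in X$, and holomorphic coordinates $z$ centered at $p$ with $\alpha_{i\bar j}(0)=\delta_{ij}$. We identify $(1,1)$-forms with their coefficient matrices.
\begin{lem}\label{implant}
Let $\psi\in\cH_J$, and let $A_1$ be a Hermitian matrix with $\Theta(A_1)\in J$. Then $\psi$ is a $C^1$-limit of potentials $\widetilde\psi\in\cH_J$ with $\chi_{\widetilde\psi}(p)=A_1$.
\end{lem}
\begin{proof}
For each $A$, the map $s\mapsto\Theta(A+s\Id)$ is a diffeomorphism of $\R$ onto $(-n\hpi,n\hpi)$. Hence $\Theta^{-1}(J)$ is diffeomorphic to the product of an interval and the space of traceless Hermitian matrices, and so is connected. Choose a smooth path $A(s)$ in $\Theta^{-1}(J)$ which equals $A_1$ for $s\leq-2$ and $A_0:=\chi_\psi(p)$ for $s\geq-1$. For large $k$ put
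\[
E(z):=\sum_{i,j}\big(A(k^{-1}\log|z|)-A_0\big)_{i\bar j}\,z_i\bar z_j .
\]
This function is smooth and supported in $\{|z|\leq e^{-k}\}$. It satisfies $\|E\|_{C^1}=O(e^{-k})$ and $(E_{i\bar j})=A(k^{-1}\log|z|)-A_0+O(k^{-1})$. By \eqref{unif}, on that ball
\[
\Theta[\psi+E]=\Theta\big(A(k^{-1}\log|z|)\big)+O(k^{-1}).
\]
So $\widetilde\psi:=\psi+E$ belongs to $\cH_J$ for large $k$, and $\chi_{\widetilde\psi}(p)=A_1$.
\end{proof}

Let $n\geq2$. For $\sigma\in(0,n\hpi)$ we put
\[
\kappa(\sigma):=
\begin{cases}
\tan\big(\sigma-(n-1)\hpi\big)&\text{if }\sigma>(n-2)\hpi,\\
-\infty&\text{otherwise}.
\end{cases}
\]
This is the infimum of $\mu_2$ over all $(\mu_2,\dots,\mu_n)\in\R^{n-1}$ with
\begin{equation}\label{mu}
\hpi+\sum_{j=2}^n\arctan\mu_j=\sigma .
\end{equation}
\begin{prop}\label{constr}
Let $n\geq2$ and $J\Subset I$. Suppose that
\begin{equation}\label{star}
\vs''(\sigma)>2\kappa(\sigma)\vs'(\sigma)\qquad\text{for some }\sigma\in J\cap(0,n\tfrac{\pi}{2}).
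\end{equation}
Then the conclusion of Theorem \ref{sing} holds.
\end{prop}
\begin{proof}
By \eqref{star} we can choose $\mu_2,\dots,\mu_n$ satisfying \eqref{mu} and $\vs''(\sigma)>2\mu_2\vs'(\sigma)$. For small $s$ put
\[
G(s):=\vs\Big(\hpi+\arctan(\mu_2+s)+\sum_{j\geq3}\arctan\mu_j\Big).
\]
Then $G(0)=\vs(\sigma)$ and $G''(0)=(1+\mu_2^2)^{-2}\big(\vs''(\sigma)-2\mu_2\vs'(\sigma)\big)>0$.

\medskip\noindent
{\bf Step 1 (a flat model).} Fix a smooth function $0\leq\beta\leq1$, compactly supported in the unit ball of $\C^n$ and equal to $1$ near $0$. For $\Lambda\geq1$ put
\[
A_\Lambda:=\diag(\Lambda,\mu_2,\dots,\mu_n),\qquad
\ell(z):=2\,\Re\,z_1+4\Lambda^{-2}\big(1-\cos(\Lambda\,\Re\,z_2)\big).
\]
The $C^2$-norm of $\ell$ on the unit ball is bounded independently of $\Lambda$. Moreover
\[
\p\ell=dz_1+a\,dz_2,\quad a:=2\Lambda^{-1}\sin(\Lambda\,\Re\,z_2),\qquad
(\ell_{i\bar j}(0))=D:=\diag(0,1,0,\dots,0).
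\]
Let $m(s)$ be any one of the functions $s$, $-s$ and $\sqrt{s^2+\e^2}$ with $0<\e\leq1$. For $0<\delta\leq1$ put $E:=\delta\beta\,m(\ell)$. Since $|m(s)|\leq|s|+1$ and $|m'|\leq1$, we have
\[
E_{i\bar j}=\delta\beta\,m''(\ell)\,\ell_i\ell_{\bar j}+O(\delta),
\]
uniformly in $\Lambda$ and $m$. The first term is non-negative and vanishes on $W:=\ker\p\ell$. So Lemma \ref{alg} gives
\[
\Theta(A_\Lambda)-O(\delta)\leq\Theta\big(A_\Lambda+(E_{i\bar j})\big)\leq\hpi+\Theta(A_\Lambda|_W)+O(\delta).
\]
The vectors $(e_2-ae_1)/\sqrt{1+a^2},e_3,\dots,e_n$ form an orthonormal basis of $W$. In this basis $A_\Lambda|_W$ is diagonal, with entries
\[
\frac{\mu_2+\Lambda a^2}{1+a^2}=\mu_2+O(\Lambda^{-1}),\quad\mu_3,\ \dots,\ \mu_n .
\]
By \eqref{mu} it follows that, everywhere on $\C^n$,
\begin{equation}\label{flat}
\big|\Theta\big(A_\Lambda+(E_{i\bar j})\big)-\sigma\big|\leq C_0(\delta+\Lambda^{-1}),
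\end{equation}
with $C_0$ independent of $\delta$, $\Lambda$ and $m$. Outside the support of $E$ this is a bound for $\Theta(A_\Lambda)$ itself.

Fix $\delta$ so small that $[\sigma-3C_0\delta,\sigma+3C_0\delta]\subset J$ and $G(\delta)+G(-\delta)>2\vs(\sigma)$. Since $\vs(\Theta(A_\Lambda\pm\delta D))\to G(\pm\delta)$ as $\Lambda\to\infty$, we can then fix $\Lambda\geq1/\delta$ with
\begin{equation}\label{mid}
\vs\big(\Theta(A_\Lambda+\delta D)\big)+\vs\big(\Theta(A_\Lambda-\delta D)\big)>2\vs(\sigma).
\end{equation}

\medskip\noindent
{\bf Step 2 (transplanting the model).} By Lemma \ref{implant}, the potentials $\psi\in\cH_J$ with $\chi_\psi(p)=A_\Lambda$ are $C^1$-dense in $\cH_J$. Take such a $\psi$, and for small $r>0$ put $E^r(z):=r^2E(z/r)$. Then $\|E^r\|_{C^1}=O(r)$, and by \eqref{unif},
\[
\Theta[\psi+E^r](z)=\Theta\big(A_\Lambda+(E_{i\bar j}(z/r))\big)+O(r)\qquad\text{for }|z|\leq r.
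\]
Both estimates are uniform in $m$. By \eqref{flat} we can fix an arbitrarily small $r$ such that $\psi+E^r\in\cH_J$ for every choice of $m$.

Put $\rho(z):=\delta r^2(\beta\ell)(z/r)$. The choices $m(s)=\pm s$ show that $\psi\pm\rho\in\cH_J$. At $p$ we have $\rho=0$, $\p\rho=\delta r\,dz_1$, and
\[
\chi_{\psi\pm\rho}=A_\Lambda\pm\delta D,\qquad
\chi_{\psi-N\rho^2}=\diag(\Lambda-2N\delta^2r^2,\mu_2,\dots,\mu_n).
\]
Thus $g(\bar F(p))>\sigma$ by \eqref{mid}, while $\Theta[\psi-N\rho^2](p)+\pi\to\sigma$ as $N\to\infty$. So \eqref{gain} holds for large $N$.

Given $\tau>0$, Proposition \ref{crit} now shows that $T(\phi_0)<\tau$ for all $\phi_0\in\cH_J$ in some open $C^0$-ball centered at $\psi+|\rho|$. For $m(s)=\sqrt{s^2+\e^2}$ with $\e$ small, the potential $\psi+E^r\in\cH_J$ lies in this ball, and it is at $C^1$-distance $O(r)$ from $\psi$. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sing}]
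We may assume that $J\subset(-n\hpi,n\hpi)$ and, by \eqref{sym}, that $J$ contains a positive number. It suffices to verify \eqref{star}. Suppose that it fails. Then $J$ misses $(0,(n-2)\hpi]$. It does not contain $(n-2)\hpi$ even when $n=2$, because $\kappa(\sigma)\to-\infty$ as $\sigma\downarrow(n-2)\hpi$. Hence $J\subset((n-2)\hpi,n\hpi)$, and on $J$ we can write $\vs=f\circ\kappa$ with $f'>0$. Since $\kappa'=1+\kappa^2$, we get
\[
(1+\kappa^2)^2f''(\kappa)=\vs''-2\kappa\vs'\leq0 .
\]
The function $\kappa\circ\theta$ is concave on $\{\theta>(n-2)\hpi\}$. This is due to G.~Chen \cite{Che21}, and it is also the limiting case $\hT\downarrow(n-1)\hpi$ of \cite[Theorem 1.1]{Tak20}. So $\vs\circ\theta$ is concave on $\theta^{-1}(J)$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{singcor}]
By \eqref{sym} we may assume that $\hT\geq0$. The ``if'' part of (1) is Theorem \ref{known1}. Since $\kappa<0$ on $(0,(n-1)\hpi)$, condition \eqref{star} holds as soon as $J$ contains a point $\sigma\in(0,(n-1)\hpi)$ with $\vs''(\sigma)\geq0$.

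Let $\hT<(n-1)\hpi$. For both the TLPF and the LBMCF, any $\sigma$ slightly larger than $\hT$ is such a point. So Proposition \ref{constr} applies to every $J\Subset(\hT-\hpi,\hT+\hpi)$ containing $\hT$. Taking $J$ so large that $\cH_J\neq\emptyset$ gives the ``only if'' part of (1). Taking $J=(\hT-\e,\hT+\e)$ with $\e$ small, so that $\hp\in\cH_J$, gives (2).

For (3), note that $(\hT-\hpi,\hT+\hpi)$ meets $(0,(n-1)\hpi)$ for every $\hT\in[0,n\hpi)$. Since $\vs''=0$, any sufficiently large $J\Subset(\hT-\hpi,\hT+\hpi)$ satisfies \eqref{star} and $\cH_J\neq\emptyset$.
\end{proof}

\section{Long time existence of the viscosity flow}\label{lte}
\begin{proof}[Proof of Theorem \ref{conv} (1)]
Put $a_-:=\min_XF[\phi_0]$ and $a_+:=\max_XF[\phi_0]$, and take $K>0$ with $|a_\pm|\leq K$. Choose a smooth diffeomorphism $\widetilde g\colon\R\to\R$, depending only on $g$ and $K$, such that $\widetilde g=g$ on $[-K,K]$ and $\inf\widetilde g'>0$. We first solve
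\begin{equation}\label{tflow}
\widetilde g(\dot\phi)=\Theta[\phi].
\end{equation}
Lemma \ref{comp} applies to this equation with no Lipschitz assumption. The functions $\phi_0+a_-t$ and $\phi_0+a_+t$ are a subsolution and a supersolution which agree at $t=0$. Perron's method \cite[Section 4]{CIL92}, whose steps other than comparison are local, gives a continuous viscosity solution $\phi$ of \eqref{tflow} lying between them.

For $s>0$, compare $\phi(\cdot,\cdot+s)$ with $\phi+a_\pm s$. This gives
\begin{equation}\label{lip}
a_-s\leq\phi(x,t+s)-\phi(x,t)\leq a_+s .
\end{equation}
Therefore every test function which touches $\phi$ from either side satisfies $\dot q\in[a_-,a_+]$ at the point of contact. Since $\widetilde g=g$ on this interval, $\phi$ is a viscosity solution of \eqref{gflow}. It is Lipschitz in $t$, so by Lemma \ref{comp} it coincides with any other viscosity solution with the same initial value. In particular it coincides with the smooth solution for $t<T(\phi_0)$.

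Finally, let $t_0>0$, and suppose that $\phi_{t_0}-q$ has a local maximum at $x_0$, where $q$ is smooth on $X$. Adding a quartic term to $q$, we may assume that the maximum is strict. Then $\phi(x,t)-q(x)-k(t-t_0)^2$ has local maxima at points $(x_k,t_k)\to(x_0,t_0)$. By \eqref{lip},
\[
\Theta[q](x_k)\geq g\big(2k(t_k-t_0)\big)\geq g(a_-)=\min_X\Theta[\phi_0].
\]
Letting $k\to\infty$ gives the lower bound for the phase. The upper bound is symmetric.
\end{proof}

\section{Convergence of the flow under the existence of a dHYM metric}\label{cvg}
\subsection{A measure estimate}
We have no modulus of continuity for $\phi_t$ which is uniform in $t$. The next lemma is the substitute. It uses paraboloids of small opening, as in \cite{Sav07}. At their contact points the equation is almost linear, and this makes the resulting fraction of the volume larger than one half. Let $\B_r$ be the ball of radius $r$ centered at $0\in\R^d$.
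\begin{lem}\label{meas}
Let $H(x,M)$ be defined for $x$ near $0\in\R^d$ and for symmetric $d\times d$ matrices $M$. Assume that $H$ is non-decreasing in $M$, and that near $(0,0)$,
\begin{equation}\label{taylor}
H(x,M)=\Tr M+O\big((|x|+\|M\|)\|M\|\big).
\end{equation}
Then the following holds for all sufficiently small $r>0$. Let $s_0>0$, and let $v_k\geq0$ be continuous functions on $\overline{\B}_{2r}$ such that
\begin{enumerate}
\item[(a)] $\inf_Uv_k\to0$ for every non-empty open set $U\subset\B_{2r}$;
\item[(b)] $H(x,D^2q)\leq r/4$ whenever $q$ is a quadratic polynomial, $v_k-q$ has a local minimum at $x\in\B_{2r}$, and $v_k(x)<s_0$.
\end{enumerate}
Then there are $\e_k\to0$ such that $|\{v_k\leq\e_k\}\cap\B_r|>\frac12|\B_r|$ for all large $k$.
\end{lem}
\begin{proof}
We first show that for small $r$ and $x\in\B_{2r}$,
\begin{equation}\label{trace}
M\geq-r\Id\ \text{ and }\ H(x,M)\leq r/4\quad\Longrightarrow\quad\Tr M\leq r/2 .
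\end{equation}
If $\Tr M>r/2$, choose $s\in(0,1)$ such that $M':=s(M+r\Id)-r\Id$ has trace $r/2$. Then $M'\leq M$ and $\|M'\|\leq(d+1)r$. So $H(x,M)\geq H(x,M')\geq r/2-Cr^2>r/4$, which proves \eqref{trace}.

Put
\[
\e_k:=\sup_{y\in\B_r}\ \min_{x\in\overline{\B}_{2r}}\Big(v_k(x)+\frac r2|x-y|^2\Big).
\]
Covering $\overline{\B}_r$ by finitely many small balls and using (a), we see that $\e_k\to0$. Fix a large $k$. Put $f(x):=v_k(x)/r+|x|^2/2$, and consider the convex function
\[
f^*(y):=\max_{x\in\overline{\B}_{2r}}\big(x\cdot y-f(x)\big).
\]
By Alexandrov's theorem, $f^*$ has a second order expansion at every point of a set $Y\subset\B_r$ of full measure. For $y\in Y$ the maximum is attained at $x=\nabla f^*(y)$. This point also minimizes $v_k+\frac r2|\cdot-y|^2$, so
\begin{equation}\label{contact}
v_k(x)\leq\e_k<s_0,\qquad |x-y|\leq\sqrt{2\e_k/r}<r .
\end{equation}
Let $\delta>0$ and $P:=D^2f^*(y)+\delta\Id>0$. For $y'$ near $y$ we have
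\[
f^*(y')\leq f^*(y)+x\cdot(y'-y)+\tfrac12\langle P(y'-y),y'-y\rangle .
\]
We insert this into $f(x')\geq x'\cdot y'-f^*(y')$ with $y'=y+P^{-1}(x'-x)$. For $x'$ near $x$, this gives
\[
f(x')\geq f(x)+y\cdot(x'-x)+\tfrac12\langle P^{-1}(x'-x),x'-x\rangle .
\]
Thus $v_k$ is touched from below at $x$ by a quadratic polynomial with Hessian $r(P^{-1}-\Id)\geq-r\Id$. By (b) and \eqref{trace}, $\Tr P^{-1}\leq d+\frac12$. By the arithmetic-geometric mean inequality,
\[
\det P^{-1}\leq\Big(1+\frac1{2d}\Big)^d\leq e^{1/2}.
\]
Letting $\delta\to0$, we obtain $\det D^2f^*\geq e^{-1/2}$ on $Y$.

The absolutely continuous part of the Monge-Amp\`ere measure of a convex function has the determinant of the pointwise Hessian as its density (see \cite[Section 4]{McC97}). Hence
\[
|\nabla f^*(Y)|\geq\int_Y\det D^2f^*\geq e^{-1/2}|\B_r| .
\]
By \eqref{contact}, the set $\nabla f^*(Y)$ is contained in $\{v_k\leq\e_k\}\cap\B_{r+o(1)}$. Since $e^{-1/2}>\frac12$, the lemma follows.
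\end{proof}

\subsection{Decay of the oscillation}
In this subsection and the next, $\hp$ is a dHYM metric. The functions $\hp+c$ with $c\in\R$ are stationary solutions. So if $\phi$ is a viscosity solution and $w:=\phi-\hp$, then by Lemma \ref{comp}, $\max_Xw_t$ is non-increasing and $\min_Xw_t$ is non-decreasing.
\begin{prop}\label{decay}
For all $K,\eta>0$ there is $c>0$ with the following property. If $\phi\in C^0(X\times[0,1])$ is a viscosity solution which is $K$-Lipschitz in $t$, then $w=\phi-\hp$ satisfies
\[
\osc_Xw_1\leq\max\{\eta,\ \osc_Xw_0-c\}.
\]
\end{prop}
\begin{proof}
Otherwise there are such solutions $\phi^k=\hp+w^k$ with $\osc_Xw^k_1>\eta$ and $\osc_Xw^k_0-\osc_Xw^k_1\to0$. Put
\[
u_k^+:=w^k-\min_Xw^k_0,\qquad u_k^-:=\max_Xw^k_0-w^k .
\]
Then
\begin{equation}\label{upm}
u_k^\pm\geq0,\qquad \min_Xu_k^\pm(\cdot,1)\to0,\qquad u_k^++u_k^-=\osc_Xw^k_0>\eta .
\end{equation}

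\medskip\noindent
{\bf Step 1.} We claim that $\inf_Uu_k^\pm(\cdot,\frac12)\to0$ for every non-empty open set $U\subset X$. The two signs are symmetric. Suppose that $u_k^+(\cdot,\frac12)\geq s_1>0$ on $U$ along a subsequence.

Let $L$ be the linearization of $F$ at $\hp$, which is elliptic and has no zeroth order term. Solve $\dot\beta=L\beta$ on $X\times[\frac12,1]$, with a non-zero smooth initial value which is supported in $U$ and takes values in $[0,1]$. By the strong maximum principle, $\min_X\beta(\cdot,1)>0$. For small $s>0$ we have $F[\hp+s\beta]\geq sL\beta-Cs^2$. Hence
\[
\hp+\min_Xw^k_0+s\beta-Cs^2\big(t-\tfrac12\big)
\]
is a subsolution. If $s\leq s_1$, it lies below $\phi^k$ at $t=\frac12$. Lemma \ref{comp} gives
\[
u_k^+(\cdot,1)\geq s\min_X\beta(\cdot,1)-Cs^2/2 .
\]
For small $s$ the right hand side is a positive constant independent of $k$, which contradicts \eqref{upm}.

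\medskip\noindent
{\bf Step 2.} Take holomorphic coordinates centered at some point of $X$, and let $d=2n$. In these coordinates
\[
\Theta[\hp+q](x)-\hT=H(x,D^2q(x)),
\]
where $H$ is smooth, non-decreasing in the real Hessian $D^2q$, and satisfies $H(x,0)=0$. Its derivative in the matrix variable at $(0,0)$ is $M\mapsto\Tr(SM)$ for some $S>0$. After a real linear change of coordinates we have $S=\Id$. Then both functions $H^\pm(x,M):=\pm H(x,\pm M)$ satisfy \eqref{taylor}. Fix $r$ so small that Lemma \ref{meas} applies to both, and put
\[
v_k^\pm(x):=\min_{t\in[0,1]}\Big(u_k^\pm(x,t)+\big(t-\tfrac12\big)^2\Big).
\]
Since $0\leq v_k^\pm\leq u_k^\pm(\cdot,\frac12)$, condition (a) holds by Step 1.

To check (b), let $s_0<\frac14$. Suppose that $v_k^\pm-q$ has a local minimum at $x$, and that $v_k^\pm(x)<s_0$. A minimizing time $t$ satisfies $|t-\frac12|<\sqrt{s_0}$, so $t\in(0,1)$. The function $u_k^\pm-q+(\,\cdot\,-\frac12)^2$ has a local minimum at $(x,t)$. Since $\phi^k$ is a supersolution (for the sign $+$) and a subsolution (for the sign $-$), we get
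\[
H^\pm(x,D^2q)\leq\max_{|a|\leq2\sqrt{s_0}}|g(a)-g(0)| .
\]
This is at most $r/4$ if $s_0$ is small, so (b) holds.

By Lemma \ref{meas}, each of $v_k^+$ and $v_k^-$ is $o(1)$ on more than half of $\B_r$. Hence there are points $x_k$ at which both tend to $0$. By the Lipschitz bound in time,
\[
u_k^\pm\big(x_k,\tfrac12\big)\leq v_k^\pm(x_k)+K\sqrt{v_k^\pm(x_k)}\longrightarrow0 .
\]
This contradicts the last inequality in \eqref{upm}.
\end{proof}

\subsection{Convergence of the flow}
We use the following special case of the parabolic version of Savin's theorem \cite{Sav07}.
\begin{thm}[{\cite[Theorem 1.1]{Wan13}}]\label{wang}
Let $G(x,M)$ be smooth for $x\in\overline{\B}_1$ and symmetric $M$, and non-decreasing in $M$. Assume that $G(x,0)=0$ and that $D_MG(x,0)$ is positive definite for all $x$. For $\gamma\in(0,1)$ there are $\eta_0,C>0$ such that every viscosity solution of $\dot w=G(x,D^2w)$ on $\B_1\times(-1,0]$ with $|w|\leq\eta_0$ belongs to the parabolic H\"older space $C^{2,\gamma}(\B_{1/2}\times(-\frac14,0])$, with norm at most $C$.
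\end{thm}
\begin{proof}[Proof of Theorem \ref{conv} (2)]
Let $K$ and $\widetilde g$ be as in Section \ref{lte}. By \eqref{tflow}, the function $w:=\phi-\hp$ is a viscosity solution of
\begin{equation}\label{weq}
\dot w=\widetilde g^{-1}\big(\Theta[\hp+w]\big).
\end{equation}
Cover $X$ by finitely many coordinate balls $\B_{1/2}$ for which $\overline{\B}_1$ is still contained in a holomorphic chart. In each of them \eqref{weq} satisfies the hypotheses of Theorem \ref{wang}. Fix $\gamma$, and let $\eta_0$ be the smallest of the resulting thresholds.

By \eqref{lip} we can apply Proposition \ref{decay}, with $\eta=\eta_0$, on consecutive unit intervals. We obtain $\osc_Xw_{t_0}\leq\eta_0$ for some $t_0\leq1+c^{-1}\osc_Xw_0$. Subtract the constant $\min_Xw_{t_0}$ from $w$. Then $0\leq w\leq\eta_0$ for all $t\geq t_0$. Theorem \ref{wang} gives uniform $C^{2,\gamma}$-bounds for $t\geq t_0+1$. Differentiating \eqref{weq} and applying the Schauder estimates, we find that $w$ is smooth for $t\geq t_0+2$, with uniform bounds on all derivatives. Since $c$ and $\eta_0$ depend on $\phi_0$ only through $K$, this gives $T_*$ as stated.

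For $t\geq t_0+2$, the fundamental theorem of calculus turns \eqref{weq} into a linear equation $\dot w=a^{i\bar j}w_{i\bar j}$, whose coefficients are bounded and uniformly elliptic. By the Harnack inequality \cite{KS80} and a finite covering of $X$, every non-negative solution $u$ of this equation on $X\times[t,t+2]$ satisfies $\max_Xu_{t+1}\leq C_1\min_Xu_{t+2}$. We apply this to $w-\min_Xw_t$ and to $\max_Xw_t-w$, and add the results:
\[
\osc_Xw_t\leq C_1\big(\osc_Xw_t-\osc_Xw_{t+2}\big).
\]
Hence $\osc_Xw_t$ decays exponentially. Since $\max_Xw_t$ and $\min_Xw_t$ are monotone, $w_t$ converges exponentially fast in $C^0$ to a constant. Interpolation with the uniform higher order bounds gives exponential convergence in every $C^k$.
\end{proof}
\begin{rk}\label{uniq}
Applied to a stationary solution, the theorem recovers the known fact that dHYM metrics are unique up to additive constants.
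\end{rk}

\subsection{$C$-subsolutions}
\begin{proof}[Proof of Corollary \ref{subcor}]
Part (1) follows from Theorems \ref{known2} and \ref{conv}.

For (2), write $\hT=-\vartheta+(n-2)\arctan\mu$ with $\vartheta\in(0,\pi)$ and $\mu\in\R$, and put $c:=\cot\vartheta$. Let $S$ be the blow-up of $\mathbb{P}^2$ at a point, with a K\"ahler form $\alpha_S$. By the addition formula for the tangent, a real $(1,1)$-form $\chi$ on $S$ has constant phase $-\vartheta$ if and only if
\begin{equation}\label{MA}
\omega:=c\,\alpha_S-\chi>0\qquad\text{and}\qquad\omega^2=(1+c^2)\alpha_S^2 .
\end{equation}
Let $\xi$ be the positive multiple of the pull-back of the hyperplane class with $\xi^2=(1+c^2)[\alpha_S]^2$. This class is nef and not K\"ahler. Let $(Y,\alpha_Y)$ be a flat complex torus of dimension $n-2$, and put
\[
X:=S\times Y,\qquad\alpha:=\alpha_S+\alpha_Y,\qquad\hc:=\hc_S+\mu\alpha_Y,\qquad[\hc_S]=c[\alpha_S]-\xi .
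\]

Choose K\"ahler classes $\xi_k\to\xi$ with $\xi_k^2=\xi^2$. By Yau's theorem \cite{Yau78} there are K\"ahler forms $\omega_k\in\xi_k$ with $\omega_k^2=(1+c^2)\alpha_S^2$. By \eqref{MA}, the forms
\[
\chi_k:=c\,\alpha_S-\omega_k+\mu\alpha_Y
\]
have constant phase $\hT$. So $e^{-\sqrt{-1}\hT}\int_X(\alpha+\sqrt{-1}\chi_k)^n$ is real and at least $\int_X\alpha^n$. Since $[\chi_k]\to[\hc]$, we get $Ze^{-\sqrt{-1}\hT}>0$.

The harmonic representatives $\gamma_k$ of $\xi_k-\xi$ tend to zero uniformly. The forms $\chi_k+\gamma_k$ lie in $[\hc]$, and their phases tend to $\hT$ uniformly by Lemma \ref{alg} (1). For large $k$ their eigenvalues are at most $\Lambda:=|c|+|\mu|+1$, so
\[
\sum_{i\neq j}\arctan\lambda_i\geq\hT-o(1)-\arctan\Lambda>\hT-\hpi .
\]
Thus their potentials are almost calibrated $C$-subsolutions.

Suppose that $\phi$ is a dHYM metric on $X$. By Remark \ref{uniq}, each translate of $\phi$ along $Y$ differs from $\phi$ by a constant, and this constant is zero by integration. So $\phi$ is a function on $S$, and $\hc_S+\dd\phi$ has phase $-\vartheta$. By \eqref{MA} the class $\xi$ is then K\"ahler, which is a contradiction.
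\end{proof}

\begin{thebibliography}{McC97}

\bibitem[Che21]{Che21} G.~Chen: \emph{The J-equation and the supercritical deformed Hermitian-Yang-Mills equation}. Invent. Math. \textbf{225} (2021), 529--602.

\bibitem[CIL92]{CIL92} M.~G.~Crandall, H.~Ishii and P.-L.~Lions: \emph{User's guide to viscosity solutions of second order partial differential equations}. Bull. Amer. Math. Soc. \textbf{27} (1992), 1--67.

\bibitem[CJ23]{CJ23} Y.~H.~Chan and A.~Jacob: \emph{Singularity formation along the line bundle mean curvature flow}. \texttt{arXiv:2310.17709}.

\bibitem[CJY20]{CJY20} T.~C.~Collins, A.~Jacob and S.-T.~Yau: \emph{$(1,1)$ forms with specified Lagrangian phase: a priori estimates and algebraic obstructions}. Camb. J. Math. \textbf{8} (2020), 407--452.

\bibitem[CP09]{CP09} J.~Chen and C.~Pang: \emph{Uniqueness of unbounded solutions of the Lagrangian mean curvature flow equation for graphs}. C. R. Math. Acad. Sci. Paris \textbf{347} (2009), 1031--1034.

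\bibitem[CY21]{CY21} T.~C.~Collins and S.-T.~Yau: \emph{Moment maps, nonlinear PDE and stability in mirror symmetry, I: geodesics}. Ann. PDE \textbf{7} (2021).

\bibitem[FYZ24]{FYZ24} J.~Fu, S.-T.~Yau and D.~Zhang: \emph{A new flow solving the LYZ equation in K\"ahler geometry}. J. Differential Geom. \textbf{128} (2024); \texttt{arXiv:2105.13576}.

\bibitem[FYZ25]{FYZ25} J.~Fu, S.-T.~Yau and D.~Zhang: \emph{The critical LYZ equation in K\"ahler geometry}. \texttt{arXiv:2511.21492}.

\bibitem[HJ20]{HJ20} X.~Han and X.~Jin: \emph{Stability of line bundle mean curvature flow}. \texttt{arXiv:2001.07406}.

\bibitem[JY17]{JY17} A.~Jacob and S.-T.~Yau: \emph{A special Lagrangian type equation for holomorphic line bundles}. Math. Ann. \textbf{369} (2017), 869--898.

\bibitem[KS80]{KS80} N.~V.~Krylov and M.~V.~Safonov: \emph{A property of the solutions of parabolic equations with measurable coefficients}. Izv. Akad. Nauk SSSR Ser. Mat. \textbf{44} (1980), 161--175.

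\bibitem[Lin23]{Lin23} C.-M.~Lin: \emph{On the solvability of general inverse $\sigma_k$ equations}. \texttt{arXiv:2310.05339}.

\bibitem[LYZ01]{LYZ01} N.~C.~Leung, S.-T.~Yau and E.~Zaslow: \emph{From special Lagrangian to Hermitian-Yang-Mills via Fourier-Mukai transform}. AMS/IP Stud. Adv. Math. \textbf{23} (2001), 209--225.

\bibitem[McC97]{McC97} R.~J.~McCann: \emph{A convexity principle for interacting gases}. Adv. Math. \textbf{128} (1997), 153--179.

\bibitem[Mil63]{Mil63} J.~Milnor: \emph{Morse theory}. Ann. of Math. Stud. \textbf{51}, Princeton Univ. Press, 1963.

\bibitem[Mur26]{Mur26} R.~Murakami: \emph{Weak solutions of the generalized Monge-Amp\`ere equation and the supercritical deformed Hermitian-Yang-Mills equation: boundary cases}. \texttt{arXiv:2605.29258}.

\bibitem[Nev13]{Nev13} A.~Neves: \emph{Finite time singularities for Lagrangian mean curvature flow}. Ann. of Math. \textbf{177} (2013), 1029--1076.

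\bibitem[Sav07]{Sav07} O.~Savin: \emph{Small perturbation solutions for elliptic equations}. Comm. Partial Differential Equations \textbf{32} (2007), 557--578.

\bibitem[SS26]{SS26} M.~Stolarski and W.-B.~Su: \emph{Finite-time singularities of Lagrangian mean curvature flow with quantitatively precise dynamics}. \texttt{arXiv:2607.03152}.

\bibitem[Sz\'e26]{Sze26} G.~Sz\'ekelyhidi: \emph{Generic neck pinch singularities along 2D Lagrangian mean curvature flow}. \texttt{arXiv:2602.15771}.

\bibitem[Tak20]{Tak20} R.~Takahashi: \emph{Tan-concavity property for Lagrangian phase operators and applications to the tangent Lagrangian phase flow}. Internat. J. Math. \textbf{31} (2020), no. 14, 2050116.

\bibitem[Tak21]{Tak21} R.~Takahashi: \emph{Collapsing of the line bundle mean curvature flow on K\"ahler surfaces}. Calc. Var. Partial Differential Equations \textbf{60} (2021), Art. 27.

\bibitem[TY02]{TY02} R.~P.~Thomas and S.-T.~Yau: \emph{Special Lagrangians, stable bundles and mean curvature flow}. Comm. Anal. Geom. \textbf{10} (2002), 1075--1113.

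\bibitem[Wan13]{Wan13} Y.~Wang: \emph{Small perturbation solutions for parabolic equations}. Indiana Univ. Math. J. \textbf{62} (2013); \texttt{arXiv:1111.5888}.

\bibitem[Yau78]{Yau78} S.-T.~Yau: \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}. Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

\end{thebibliography}
\end{document}
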